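# Nahm transform of doubly-periodic instantons of arbitrary energy

Claude

*Autonomous unpublished manuscript*

**Abstract.** Jardim identified a class of $SU(2)$ instantons on $T\times\mathbb C$ with singular solutions of Hitchin's equations on the dual torus, and Mochizuki extended this to all unitary instantons of finite energy. We remove every hypothesis at infinity. Instantons without flat factors correspond bijectively to admissible weak solutions of Hitchin's equations of finite index, with no source terms and no boundary conditions. The rank of the solution equals the charge of the instanton, finite or infinite. The equations hold classically outside a set of Hausdorff dimension zero, which can be dense. The correspondence extends to 't Hooft flux, where it shows that the instanton of charge $1/n$ exists and is unique up to translation.

## 1 Overview and statement of the results

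The ADHM construction [1] and Nahm's version of it for monopoles are instances of a non-linear Fourier transform. For a lattice of rank two, this transform relates anti-self-dual (ASD) connections on $M=T\times\mathbb C$ to Hitchin's equations on the dual torus $\hat T$. The existing theorems all restrict the behaviour at infinity:

- Jardim [12] treated $SU(2)$ instantons with quadratic curvature decay whose holomorphic bundle extends to $T\times\mathbb P^1$.
- Biquard and Jardim [2] showed that the extension follows from the decay.
- Mochizuki [16] proved, in every rank, that instantons of finite energy correspond to wild harmonic bundles on $\hat T$.

Many natural instantons on $M$ have infinite energy. Examples are periodic monopoles [3], pull-backs from four-tori, and the abelian instantons attached to entire functions, whose curvature can grow arbitrarily fast. In general there is no asymptotic model and no extension to $T\times\mathbb P^1$, and the twisted Dirac operators may all fail to be Fredholm. We prove the correspondence in this generality.

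### 1.1 Instantons and Hitchin's equations

Put $z=x_1+ix_2$ and $w=x_3+ix_4$. Let $\Lambda$ be a lattice in the $z$-plane and $T=\mathbb C/\Lambda$. Let $\sigma_1,\dots,\sigma_4$ be the quaternions $1,\mathbf i,\mathbf j,-\mathbf k$, viewed as $2\times2$ matrices. Repeated indices are summed.

**Instantons.** An *instanton* is a smooth ASD unitary connection $\nabla$ on a hermitian bundle $E\to M$ of finite rank. Its *charge* is
$$k=\frac1{8\pi^2}\int_M|F|^2\in[0,\infty],\qquad |F|^2=\sum_{\mu<\nu}\operatorname{Tr}F_{\mu\nu}^*F_{\mu\nu}.$$
It is *without flat factors* if no flat line bundle is a direct summand. Equivalently, its pull-back to $\mathbb R^4$ has no non-zero parallel section, since $\Lambda$ would have an eigenvector among such sections.

**Higgs pairs.** Let $\hat T=\mathbb R^2/\{\xi:\xi\cdot\Lambda\subset2\pi\mathbb Z\}$, with Haar probability measure. A connection $B$ and a Higgs field $\Phi=\frac12\varphi\,(d\xi_1+i\,d\xi_2)$ amount to four symmetric operators,
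$$X_1=i\nabla^B_1,\qquad X_2=i\nabla^B_2,\qquad X_3+iX_4=\varphi .$$
Hitchin's equations $F_B+[\Phi,\Phi^*]=0$, $\bar\partial_B\Phi=0$ say that $[X_\mu,X_\nu]$ is an ASD two-form. We use their weak form, which makes sense in any rank.

Let $V$ be a measurable field of separable Hilbert spaces on $\hat T$. Put $H=L^2(\hat T,V)$, and let $U_\lambda$ be multiplication by $e^{-i\xi\cdot\lambda}$ for $\lambda\in\Lambda$. A *Higgs pair* on $V$ consists of symmetric operators $X_1,\dots,X_4$ on a common dense domain $Q\subset H$. The domain is $U_\lambda$-invariant and complete in the joint graph norm, and
$$X_\mu U_\lambda=U_\lambda(X_\mu+\lambda_\mu),\tag{1.1}$$
$$\langle X_\mu u,X_\nu u'\rangle-\langle X_\nu u,X_\mu u'\rangle\ \text{ is ASD for all }u,u'\in Q.\tag{1.2}$$
Condition (1.1) is the Leibniz rule. Isomorphisms are measurable unitary bundle maps, that is, unitaries commuting with the $U_\lambda$, which intertwine the $X_\mu$.

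The pair is *admissible* if for every $x\in\mathbb R^4$ there is $c_x>0$ with
$$q_x(u):=\sum_\mu\|(X_\mu-x_\mu)u\|^2\ge c_x\|u\|^2 .$$
Its *index* is then the dimension of the cokernel of $\mathcal D_x=\sigma_\mu(X_\mu-x_\mu):Q^2\to H^2$, which does not depend on $x$ (section 4).

The pair is *complete* if $Q=\bigcap_\mu\operatorname{Dom}X_\mu^*$. This says that $Q$ contains every $u\in L^2$ for which $\nabla^Bu$, $\Phi u$ and $\Phi^*u$ lie weakly in $L^2$, so that no boundary condition is imposed.

### 1.2 Statement of the main results

**Main Theorem 1.** *For $n\ge1$ and $k\in\{1,2,\dots,\infty\}$, the Nahm transform gives a bijection between:*

- *gauge equivalence classes of instantons on $T\times\mathbb C$ without flat factors, of rank $n$ and charge $k$;*
- *isomorphism classes of admissible Higgs pairs of index $n$ with $\dim V_\xi=k$ almost everywhere.*

*Every instanton without flat factors, and every admissible pair of finite non-zero index, occurs in these lists. All these pairs are complete.*

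For finite $k$ this is the transform of [12, 16] (section 7.1). The second theorem describes the singularities for arbitrary $k$.

Let $E_\xi$ be $E$ with the connection $\nabla_\xi=\nabla+i\xi$. The fibre $V_\xi$ of the transform is the space of $L^2$ harmonic spinors of $E_\xi$ on $M$. Let $P_\xi$ be the orthogonal projection onto it, so that $\varphi_\xi=P_\xi w$. Put $\langle w\rangle=(1+|w|^2)^{1/2}$, and let $\mathcal S$ denote the sections $\phi$ with $\langle w\rangle^N\phi\in L^2$ for all $N$.

**Main Theorem 2.** *For every instanton without flat factors, the following hold at all $\xi\in\hat T$ outside a set of Hausdorff dimension zero.*

*(a) $\dim V_\xi=k$ and $P_\xi\mathcal S\subset\mathcal S$. Thus $V_\xi^\infty=V_\xi\cap\mathcal S$ is dense in $V_\xi$ and is preserved by the Higgs field.*

*(b) For $\phi\in\mathcal S$, the map $\eta\mapsto P_{\xi+\eta}\phi\in L^2$ has a Taylor expansion to all orders at $0$, with coefficients in $\mathcal S$. Hitchin's equations hold on $V_\xi^\infty$, with $F_B=P\,dP\wedge dP$ and $\nabla^B\varphi=P(dP\,w+w\,dP)$.*

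*(c) For each $w_0\in\mathbb C$, the kernel and cokernel of $\varphi_\xi-w_0$ on $V_\xi^\infty$ are $H^0$ and $H^1$ of $E_\xi|_{T\times\{w_0\}}$.*

*There are instantons for which $P_\xi\mathcal S\subset\mathcal S$ fails on a dense $G_\delta$ subset of $\hat T$.*

So the exceptional set cannot in general be taken countable or closed. Part (c) extends the matching of spectral curves in [12]. Section 7.2 treats $PU(n)$ instantons.

The algebraic identities of sections 3–5 are operator versions of known identities for finite ADHM matrices, due to Corrigan, Fairlie, Goddard and Templeton [4], Osborn [17], and Corrigan and Goddard [5]. Infinite ADHM data appear in [13, 20]. Such data include an extra space at infinity, which produces source terms in Hitchin's equations. For charge one, Hayashi and Tanizaki [10] argue from a scaling ansatz that the zero modes have no component in that space.

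Our main analytical point is that two periods always improve the decay of the Green's function by a logarithmic factor, and this makes the extra space unnecessary. Integrality of finite charges is known [16, 21]. The equality of rank and charge for $k=\infty$ has a two-dimensional analogue in [18].

## 2 Analytical background

### 2.1 The Dirac operator

In sections 2 and 3, $E$ is an instanton without flat factors, pulled back to $\mathbb R^4$. Write $r=|x|$, $\mathbf x=x_\mu\sigma_\mu$, $\Delta=\nabla^*\nabla$ and $\partial^2=\partial_\mu\partial_\mu$. The symbol $\operatorname{tr}$ is the trace of a $2\times2$ matrix.

The two-form $\sigma_\mu^*\sigma_\nu-\delta_{\mu\nu}$ is self-dual, and $\sigma_\mu\sigma_\nu^*-\delta_{\mu\nu}$ is ASD. For any matrix $m$,
$$\sigma_\mu^*m\sigma_\mu=2(\operatorname{tr}m)I,\qquad \sigma_\mu\sigma_\nu^*\sigma_\mu=-2\sigma_\nu.\tag{2.1}$$
A spinor is a row of two sections of $E$. Put
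$$Ds=\nabla_\mu s\,\sigma_\mu^*,\qquad D^*\psi=-\nabla_\mu\psi\,\sigma_\mu ,$$
so that $D^*D=\Delta$. These operators act on matrices of sections row by row.

Let $\dot H^1$ be the completion of the test sections in the norm $\|\nabla s\|$. The inequalities of Kato and Hardy give $\|s/r\|\le\|\nabla s\|$. Since $\|Ds\|=\|\nabla s\|$, we have $L^2=\ker D^*\oplus D\dot H^1$.

The heat kernel of $\Delta$, on $\mathbb R^4$ or with Dirichlet conditions, is bounded in norm by the Euclidean one [11]. Hence there is a Green's function $G(x,y)=G(y,x)^*$ with $|G|\le(4\pi^2|x-y|^2)^{-1}$, and $G\phi\in\dot H^1$ for test sections $\phi$. Harmonic sections have subharmonic norm. So $G(\cdot,y)e$ is the only solution of $\Delta g=e\,\delta_y$ that tends to zero.

All integrations by parts on $\mathbb R^4$ use a cut-off $\chi_R=\chi(r/R)$. For $\langle Dt,\psi\rangle$ the error is at most $C\int_{R<r<2R}r^{-1}|t||\psi|$.

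### 2.2 Decay of the Green's function

The bound $r^{-2}$ just fails to be square-integrable at infinity. Periodicity repairs this.

**Proposition 2.1.** *If $\Delta s=0$ and $|s|\le r^{-2}$ for $r\ge R_0$, then $|s|\le Cr^{-2}(\log r)^{-3/5}$ for $r\geq R_1$. The constants depend only on $E$ and $R_0$.*

*Proof:* Some ball carries no parallel section. Choose $a$ so that every ball $B_a(x)$ with $|w|\le1$ contains a $\Lambda$-translate of it. By periodicity and compactness there is $c>0$ such that $\|\nabla s\|\ge c\|s\|$ in $L^2(B_a(x))$ for all these $x$.

Put $s_y(x)=r^2s(x+y)$, and
$$h(x)=\int_{|y|<a}|s_y(x)|^2dy,\qquad \mathcal E(x)=\int_{|y|<a}|\nabla s_y(x)|^2dy,\qquad \mathcal L=r^4\partial_\mu r^{-4}\partial_\mu .$$
For large $r$, the function $h$ is bounded and $\nabla_\mu(r^{-4}\nabla_\mu s_y)=0$. Thus $\mathcal Lh=2\mathcal E$ and $|dh|^2\le4h\mathcal E$. Also $\mathcal E\ge(c-2/r)^2h$ on the tube $|w|\le1$.

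Where $u=h^{5/8}$ is positive, we get $\mathcal Lu\ge\frac5{16}h^{-3/8}\mathcal E$. So $\mathcal Lu\ge0$ there, and $\mathcal Lu\ge c_1u$ on the tube for some $c_1>0$.

We construct a barrier. Let $\theta(w)$ be smooth and equal to $C_0+\log|w|$ for $|w|\ge1$. By adding a constant, arrange that $\theta\ge1$ and $c_1\theta\ge\partial^2\theta+1$ for $|w|\le1$. With $t=\log r$ and $p=7/4$,
$$\mathcal L(\theta t^{-p})=t^{-p}\Big\{\partial^2\theta+r^{-2}\Big[-\Big(4+\frac{2p}t\Big)x_\mu\partial_\mu\theta+\frac\theta t\Big(2p+\frac{p(p+1)}t\Big)\Big]\Big\}.$$
Off the tube, $\partial^2\theta=0$ and the square bracket is at most $-\frac12+O(1/t)$. So for $r\ge R_1$ the left side is negative off the tube, and less than $c_1\theta t^{-p}$ on it.

Since $\mathcal Lr^2=0$, the function $u-C\theta t^{-p}-\varepsilon r^2$ has no positive interior maximum. Choose $C$ so that it is negative on $r=R_1$, and let $\varepsilon\to0$. We obtain $u\le C't^{-3/4}$, that is, $h\le C''t^{-6/5}$. The mean value inequality for $|s|^2$ concludes the proof. ∎

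**Corollary 2.2.** *For $g=G(\cdot,y)e$, both $g$ and $r\nabla g$ are square-integrable near infinity, locally uniformly in $(y,e)$. The same holds for $G\phi$ if $\phi$ is a test section. Every bounded harmonic section vanishes.*

*Proof:* The first two claims follow from Proposition 2.1 and Caccioppoli's inequality on dyadic annuli. If $s$ is bounded and harmonic, Caccioppoli's inequality bounds $\|\Delta(\chi_Rs)\|$ independently of $R$. Hence $\langle e,s(y)\rangle=\int\langle g,\Delta(\chi_Rs)\rangle\to0$. ∎

## 3 Nahm transform of an instanton

### 3.1 The Higgs pair

Let $H$ be the $L^2$ kernel of $D^*$ on $\mathbb R^4$, with orthogonal projection $P$. Define
$$Q_0=\{\psi\in H:r\psi\in L^2\},\qquad X_\mu\psi=P(x_\mu\psi).$$
For a test spinor $\phi$, Corollary 2.2 gives $P\phi=\phi-DGD^*\phi\in Q_0$. So $Q_0$ is dense. The $X_\mu$ are symmetric, hence closable, and we let $Q$ be the closure of $Q_0$ in the joint graph norm. The translations $U_\lambda\psi=\psi(\cdot-\lambda)$ satisfy (1.1).

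The Bloch transform
$$\hat\psi(\xi)(x)=\sum_\lambda e^{-i\xi\cdot(x+\lambda)}\psi(x+\lambda)$$
identifies $H$ with $L^2(\hat T,V)$ and $U_\lambda$ with $e^{-i\xi\cdot\lambda}$. It turns $X_1$, $X_2$ and $X_3+iX_4$ into $iP_\xi\partial_{\xi_1}$, $iP_\xi\partial_{\xi_2}$ and $P_\xi w$. These are the usual formulas for the Nahm transform.

For $\psi\in Q_0$, Hardy's inequality provides a solution $s\in\dot H^1$ of $\Delta s=\psi$, which is smooth. Since $D^*(x_\mu\psi)=-\psi\sigma_\mu$, we have $X_\mu\psi=x_\mu\psi+D(s\sigma_\mu)$. Therefore
$$\langle X_\mu\psi,X_\nu\psi'\rangle=\langle x_\mu\psi,x_\nu\psi'\rangle-\langle\nabla s,\nabla s'\sigma_\nu\sigma_\mu^*\rangle.\tag{3.1}$$
This proves (1.2).

**Proposition 3.1.** *For $\psi\in Q$, $\psi'\in H$ and $y\in\mathbb R^4$,*
$$|\langle\psi',\psi\rangle|\le\big\||x-y|^{-1}\psi'\big\|\,q_y(\psi)^{1/2}.$$
*In particular the pair is admissible.*

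*Proof:* We may take $y=0$ and $\psi\in Q_0$. By (3.1), $q_0(\psi)=\|r\psi\|^2-4\langle\psi,s\rangle$. Put
$$\ell=r^2\psi-4s+2D(s\mathbf x).$$
Then $\ell/r\in L^2$. Also $D^*\ell=0$, because $\Delta(s\mathbf x)=\psi\mathbf x-2\nabla_\mu s\,\sigma_\mu$. As distributions, $r^{-2}\ell=\psi+2D(r^{-2}s\mathbf x)$.

Since $s/r$, $\ell/r$ and $r\psi$ lie in $L^2$, we may integrate by parts to get
$$\|\ell/r\|^2=\langle\psi,\ell\rangle=q_0(\psi),\qquad\langle\psi',\psi\rangle=\langle\psi'/r,\ell/r\rangle .$$
This gives the inequality. Interior elliptic estimates give $\|\psi'/r\|\le C\|\psi'\|$, and admissibility follows on taking $\psi'=\psi$. ∎

### 3.2 The cokernel of $\mathcal D$

We regard elements of $H^2$ as matrices whose rows lie in $H$. Put $K(x,y)=4\pi^2|x-y|^2G(x,y)$.

**Proposition 3.2.** *There are canonical isometries $\iota_y$ from $E_y$ onto $(\mathcal D_yQ^2)^\perp$ with the following properties.*

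1. *$\iota_x^*\iota_y=K(x,y)$, and the covariant derivative of this in $x$ vanishes at $x=y$.*
2. *For $\Theta\in H^2$, the section $s_\Theta(x)=\iota_x^*\Theta$ is smooth, and $\Delta s_\Theta=4\pi\operatorname{tr}\Theta$.*

*Proof:* Take $y=0$. Write $g=G(\cdot,0)e$ and $K=4\pi^2r^2g$, and define
$$\iota_0e=4\pi gI-2\pi D(g\mathbf x)=-2\pi\big(2gI+\mathbf xD(gI)\big).$$
As distributions $\Delta(g\mathbf x)=-2\nabla_\mu g\,\sigma_\mu$, so $D^*\iota_0e=0$. Thus $\iota_0e$ is smooth, and it lies in $H^2$ by Corollary 2.2. Direct calculation and (2.1) give
$$D(KI)=-2\pi\mathbf x^*\iota_0e,\qquad D^*(\mathbf x^*\Theta)=-2(\operatorname{tr}\Theta)I\quad(\Theta\in H^2).\tag{3.2}$$
Hence $\Delta K=4\pi\operatorname{tr}\iota_0e$, so $K$ is smooth, and $\nabla K(0)=0$. The delta function in $\Delta g$ shows that $K(0)=e$.

Integration by parts gives
$$\langle\iota_0e,\Theta\rangle=4\pi\int\langle g,\operatorname{tr}\Theta\rangle.\tag{3.3}$$
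Apply this at a point $y'$, with $g'=G(\cdot,y')e'$ and $\Theta=\iota_0e$. Since $g'$, $r^{-2}K$ and $r^{-1}\nabla K$ are square-integrable near infinity,
$$\langle\iota_{y'}e',\iota_0e\rangle=\int\langle g',\Delta K\rangle=\lim_{R\to\infty}\int\langle g',\Delta(\chi_RK)\rangle=\langle e',K(y')\rangle .$$
This proves (1), and shows that $\iota_y$ is isometric and continuous in $y$. By (3.3) and Fubini's theorem, $\langle\phi,s_\Theta\rangle=4\pi\langle G\phi,\operatorname{tr}\Theta\rangle$ for test sections $\phi$. This gives (2).

It remains to find the image. For $\Xi\in Q_0^2$, (3.2) gives
$$\langle\iota_0e,\mathcal D_0\Xi\rangle=-\frac1{2\pi}\langle D(KI),\Xi\rangle=0.$$
Conversely, let $\Theta\in H^2$ be orthogonal to $\mathcal D_0Q^2$ and to $\iota_0E_0$. Then $s=s_\Theta$ is bounded and $s(0)=0$. For a test matrix $\phi$, by (3.2) and Corollary 2.2,
$$0=\langle\Theta,\mathcal D_0P\phi\rangle=\langle\mathbf x^*\Theta,\phi-DGD^*\phi\rangle=\Big\langle\mathbf x^*\Theta+\frac1{2\pi}D(sI),\phi\Big\rangle .$$
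So $D(sI)=-2\pi\mathbf x^*\Theta$. Multiplying by $\mathbf x$ and taking the trace gives $r^2\Delta s+4x_\mu\nabla_\mu s=0$. As $s(0)=0$, this says that $r^{-2}s$ is harmonic on all of $\mathbb R^4$. It tends to zero, so $s=0$ and $\Theta=0$. ∎

## 4 Instantons from the inverse transform

Now start from any admissible Higgs pair. Let $Q\subset H\subset Q'$, where $Q'$ is the antidual of $Q$. By symmetry, $Y_\mu=X_\mu-x_\mu$ extends to a bounded map $H\to Q'$.

Admissibility says that $L_x=Y_\mu Y_\mu:Q\to Q'$ is invertible. Its inverse $f=f_x$ is smooth in $x$. Equation (1.2) says that $\mathcal D^*\mathcal D=L\otimes I$. So
$$\Pi=1-\mathcal Df\mathcal D^*$$
is the orthogonal projection of $H^2$ onto $E_x=\ker\mathcal D_x^*$. It is smooth in norm, so its rank is constant. We assume that this rank is finite. The *inverse transform* is the bundle $E$ with the connection $\nabla=\Pi\,d$. By (1.1), $U_\lambda E_x=E_{x+\lambda}$, so it descends to $M$.

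Put $\tau=\operatorname{tr}\Pi=2-2Y_\mu fY_\mu$, a non-negative operator of finite rank on $H$. Differentiating $fL=1$ and $\Pi\mathcal D=0$ gives
$$\partial_\mu f=2fY_\mu f,\qquad \partial_\mu\Pi=\Pi\sigma_\mu f\mathcal D^*+\mathcal Df\sigma_\mu^*\Pi .\tag{4.1}$$
Differentiating again and using (2.1),
$$\partial^2f=-4f\tau f,\qquad\partial^2\Pi=-4(\Pi f+f\Pi)+4\mathcal Df\tau f\mathcal D^*.\tag{4.2}$$
In the same way, for constant $h\in H^2$,
$$\nabla_\mu(\Pi h)=\Pi f\sigma_\mu\mathcal D^*h,\qquad\Delta(\Pi h)=4\Pi fh,\qquad F_{\mu\nu}=\Pi f(\sigma_\mu\sigma_\nu^*-\sigma_\nu\sigma_\mu^*)\Pi .\tag{4.3}$$
In particular $\nabla$ is ASD.

Let $\epsilon_1,\epsilon_2$ be the standard basis of $\mathbb C^2$. For $c\in Q'$, the function $\langle c,fc\rangle$ is non-negative, and superharmonic by (4.2). It therefore dominates its Riesz potential:
$$\frac1{\pi^2}\int\sum_a\frac{|\Pi_x(f_xc\otimes\epsilon_a)|^2}{|x-y|^2}\,dx\le\langle c,f_yc\rangle .\tag{4.4}$$
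Its means over spheres about $0$ are bounded. By Cauchy–Schwarz, so are those of $|\langle u',fu\rangle|$ for $u,u'\in H$. Recall that a harmonic function whose absolute value has bounded spherical means is constant.

**Lemma 4.1.** *The components of the vectors in $\bigcup_xE_x\subset H^2$ span a dense subspace of $H$.*

*Proof:* Suppose $\Pi_x(u\otimes\epsilon_a)=0$ for all $x$ and $a$. By (4.3), $\tau fu=0$, so $fu$ is harmonic and hence constant. The coefficient of $|x|^2$ in $L_x(fu)=u$ then gives $fu=0$. So $u=0$. ∎

**Lemma 4.2.** *For $e\in E_y$ we have $K(x,y)e=\Pi_xe$. The instanton $E$ is without flat factors.*

*Proof:* Take $y=0$. Since $\mathcal D_x^*e=-\mathbf x^*e$,
$$\nabla_\mu(\Pi e)=-\Pi f\sigma_\mu\mathbf x^*e.\tag{4.5}$$
Together with (4.3), this gives $\Delta(r^{-2}\Pi e)=4\pi^2e\,\delta_0$. The first claim follows from the uniqueness of $G$.

If $s$ is parallel, that uniqueness also gives $K(x,y)s(y)=s(x)$. So $\Pi_xs(y)=s(x)$. These vectors have equal norms, so $s$ is a constant vector of $H^2$. Then $\mathcal D_x^*s=0$ for all $x$, which forces $s=0$. ∎

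## 5 Completing the proof of Main Theorem 1

### 5.1 The transforms are mutually inverse

Start from an instanton. By Proposition 3.2, $\iota^*$ is a $\Lambda$-equivariant isometry from its double transform to $E$. It is smooth because it takes $\Pi\Theta$ to $s_\Theta$.

It takes the section $\Pi_x\iota_ye$ to $K(x,y)e$, and both have zero covariant derivative at $y$. So it preserves the connections, and the double transform is $E$. The other direction follows from the next proposition.

**Proposition 5.1.** *Given two admissible pairs of finite index, every isomorphism between their inverse transforms over $\mathbb R^4$ is induced by a unique unitary $W:H\to\tilde H$. It satisfies $WQ=\tilde Q$ and $WX_\mu=\tilde X_\mu W$.*

*Proof:* Let $e\in E_y$ and let $m$ be a constant matrix. The section $\Pi me$ is bounded, and its Laplacian is $4\Pi fme$. For $x\ne y$, the four matrices $\sigma_\mu(\mathbf x-\mathbf y)^*$ form a basis of all matrices. So by (4.5), this Laplacian is a universal linear combination of the $\nabla_\mu K(x,y)e$.

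Bounded harmonic sections vanish, so the connection determines $\Pi_xme$. It therefore determines $\langle e',me\rangle$ for all $e'\in E_x$, that is, all inner products of components. Lemma 4.1 now gives a unique $W$.

Identify $H$ with $\tilde H$, so that $\Pi=\tilde\Pi$. By (4.3), $\Pi f=\Pi\tilde f$ on $H^2$. Hence $f\tau f=\tilde f\tau\tilde f$ on $H$, and $f-\tilde f$ is harmonic, so constant. This constant is annihilated by every $\Pi_x$, so it vanishes by Lemma 4.1.

The closed form $q_x$ and its domain are determined by $f_x|_H$. Thus $Q=\tilde Q$ and $q_x=\tilde q_x$. The terms linear in $x$ give $X_\mu=\tilde X_\mu$. ∎

By uniqueness, $W$ commutes with the $U_\lambda$ if the isomorphism does. This establishes the bijection.

From now on the pair is the transform of $E$. Comparing (4.3) with Proposition 3.2(2), and then (4.4) with Proposition 3.1, gives for $\psi\in H$
$$\Pi_x(f_x\psi\otimes\epsilon_a)=\pi\,\psi(x)\epsilon_a,\qquad\langle\psi,f_y\psi\rangle=\int\frac{|\psi(x)|^2}{|x-y|^2}\,dx.\tag{5.1}$$

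### 5.2 Absence of boundary conditions

**Proposition 5.2.** *The pair is complete.*

*Proof:* Let $Q^+$ consist of the $u\in H$ for which every $X_\mu u\in Q'$ lies in $H$. We must show that $Q^+=Q$.

For $u\in Q^+$, define a spinor $\beta_u$ by $\beta_u\epsilon=\Pi\mathcal Dh$, where $h=u\otimes\epsilon$. It grows at most linearly. Since $\beta_u\epsilon=\Pi\mathcal D_0h-x_\nu\Pi\sigma_\nu h$, (4.3) and (2.1) give
$$\Delta\beta_u\epsilon=4\Pi f\mathcal Dh+2\Pi f\sigma_\nu\mathcal D^*\sigma_\nu h=0 .$$
We have $\mathcal D^*\mathcal Dh=Lu\otimes\epsilon+c\epsilon$, where $c=\sum_{\mu<\nu}[X_\mu,X_\nu]u\otimes\sigma_\mu^*\sigma_\nu$. This is a trace-free matrix with entries in $Q'$, independent of $x$. With $v=u-fLu$, (4.3) gives
$$\nabla_\mu\beta_u\,\epsilon=-\Pi(v\otimes\sigma_\mu\epsilon)+\Pi f\sigma_\mu c\epsilon .\tag{5.2}$$

*Step 1: every $\beta_u$ is zero.* By Li's theorem [14], a vector space of sections over $\mathbb R^4$ with subharmonic $|s|^2$ and at most linear growth is finite-dimensional. The $\beta_u$ form such a space, and it is $\Lambda$-invariant. If it is non-zero, it contains a joint eigenvector $\beta$ of $\Lambda$. The eigenvalues have modulus one because of the growth bound.

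Let $\delta(x)$ be the distance from $(\nabla_\mu\beta)_\mu$ to the space of quadruples of the form $(\kappa\sigma_\mu)_\mu$. This function is periodic, and $\delta/r\in L^2$ by (5.2) and (4.4). As $\sum_{\lambda\ne0}|\lambda|^{-2}=\infty$, it vanishes.

Thus $\nabla_\mu\beta=\kappa\sigma_\mu$ for a spinor $\kappa$. It follows that $\partial^2|\beta|^2=8|\kappa|^2$ and $\big|d|\beta|^2\big|\le2|\beta||\kappa|$. So $(1+|\beta|^2)^{-1}$ is a positive superharmonic function on $T\times\mathbb C$, and must be constant. Then $\kappa=0$ and $\beta$ is parallel, a contradiction.

*Step 2.* Subtracting $f_0L_0u\in Q$ from $u$, we may assume that $L_0u=0$. By Step 1 and (5.2), $\Pi m(vI-fc)=0$ for every matrix $m$. Hence $\tau$ annihilates each entry of $vI-fc$, and so its trace $2v$.

By (4.1), $\partial_\mu v=2fY_\mu v$ and $\partial^2v=-4f\tau v=0$. So
$$\langle u,u-v\rangle=r^2\langle u,fu\rangle-2x_\mu\langle u,fX_\mu u\rangle$$
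is harmonic and vanishes at the origin. The mean of $|x-y|^{-2}$ over $|x|=r$ is $\min(r^{-2},|y|^{-2})$. By (5.1), the spherical means of the right side therefore tend to $\|u\|^2$. Hence $u=0$. ∎

### 5.3 Rank and charge

Let $b(x)=\sum_i|\psi_i(x)|^2$, summed over an orthonormal basis of $H$. Put $\rho=\operatorname{Tr}(\Pi f)$. Both functions are periodic. By (5.1), $\pi^2b=\operatorname{Tr}(\Pi f^2)\ge\rho^2/n$.

**Lemma 5.3.** $8\pi^2b=|F|^2+\partial^2\rho$.

*Proof:* Put $a_1=\operatorname{Tr}(\Pi f^2)$, $a_2=\operatorname{Tr}(\Pi f\tau f)$ and $a_3=\operatorname{Tr}(\Pi f\Pi f)$. We have
$$\operatorname{tr}(\mathcal D^*f\mathcal D)=2-\tau,\qquad\sigma_\mu\mathcal D^*fY_\mu=1-\tau+\Pi.$$
With (4.1) and (4.2), these give
$$\operatorname{Tr}(f\,\partial^2\Pi)=\operatorname{Tr}(\Pi\,\partial^2f)=-4a_2,\qquad2\operatorname{Tr}(\partial_\mu\Pi\,\partial_\mu f)=8(a_1-a_2+a_3).$$
By (4.3) and (2.1), $|F|^2=8\operatorname{Tr}\big(\Pi f(2\tau-\Pi)f\big)=16a_2-8a_3$. Adding these gives $|F|^2+\partial^2\rho=8a_1$. ∎

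**Proposition 5.4.** *$\dim V_\xi=k$ for almost every $\xi$.*

*Proof:* Let $\vartheta_R=\chi(\log|w|/\log R)^4$, where $\chi$ is non-increasing, equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. As $R\to\infty$,
$$\vartheta_R\uparrow1,\qquad\int_M|\partial^2\vartheta_R|=O(1/\log R),\qquad\int_M|\partial^2\vartheta_R|^2/\vartheta_R\to0 .$$
Define $b_\xi$ from $V_\xi$ as $b$ was defined from $H$, and put $N_R(\xi)=\int_M\vartheta_Rb_\xi$. Each $N_R$ is bounded, by elliptic estimates, and $N_R(\xi)\uparrow\dim V_\xi$. By the Bloch decomposition, its Fourier coefficients are
$$\hat N_R(\lambda)=\int_M\vartheta_R\operatorname{Tr}P(x+\lambda,x).$$

For $\lambda=0$ we have $\hat N_R(0)=\int_M\vartheta_Rb$. Lemma 5.3 and Cauchy–Schwarz give
$$\Big|8\pi^2\hat N_R(0)-\int_M\vartheta_R|F|^2\Big|=\Big|\int_M\rho\,\partial^2\vartheta_R\Big|\le o(1)\,\hat N_R(0)^{1/2}.$$
So $\hat N_R(0)\to k$, whether $k$ is finite or not.

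Off the diagonal, the spinor trace of the kernel of $P=1-DGD^*$ is $-2\nabla_\mu^x\nabla_\mu^yG$. This equals $-(\nabla^x+\nabla^y)^2G$, because $G$ is harmonic in each variable. Hence $\operatorname{Tr}P(x+\lambda,x)=-\partial^2\big[\operatorname{Tr}G(x+\lambda,x)\big]$ for $\lambda\ne0$. Integrating by parts,
$$|\hat N_R(\lambda)|\le\frac C{|\lambda|^2\log R}\qquad(\lambda\ne0).\tag{5.3}$$
So $N_R-\hat N_R(0)\to0$ in $L^2(\hat T)$, and a subsequence converges almost everywhere. ∎

This proves Main Theorem 1.

## 6 Singular set and spectral data

We now work on $M$ and prove Main Theorem 2.

### 6.1 Regular points

For large $a$, no $\nabla_\xi$ has a parallel section on $\{|w|\le a\}$. Since $\hat T$ is compact, the $L^2$ norm of $s$ there is at most $C\|\nabla_\xi s\|$. Kato's inequality and radial integration then give
$$\|\langle w\rangle^{-2}s\|\le C\|\nabla_\xi s\|\qquad\text{uniformly in }\xi.\tag{6.1}$$
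So the completion $\dot H^1_\xi$ of the test sections is a space of sections. For $\phi,\phi'\in\mathcal S$, the equation $\Delta_\xi s=\phi+\nabla_\xi^*\phi'$ has a unique solution in it, which we denote by $G_\xi(\phi+\nabla_\xi^*\phi')$. We have $P_\xi=1-D_\xi G_\xi D_\xi^*$.

Call $\xi$ *regular* if for some $\alpha\in[0,1)$ and some $C$,
$$\|\langle w\rangle^{-\alpha}s\|\le C\|\nabla_\xi s\|\quad\text{for all test sections }s.\tag{6.2}$$

**Proposition 6.1.** *The points that are not regular form a set of Hausdorff dimension zero.*

*Proof:* For a disc $\Omega\subset\mathbb C$ of radius $l\ge1$, let $\nu_\Omega(\xi)^2$ be the first Dirichlet eigenvalue of $\Delta_\xi$ on $T\times\Omega$. The function $\nu_\Omega$ is $1$-Lipschitz. The Bloch decomposition and the heat kernel bound on $\mathbb R^2\times\Omega$ give
$$\int_{\hat T}e^{-l^2\nu_\Omega^2}\,d\xi\le\int_{\hat T}\operatorname{Tr}e^{-l^2\Delta_\xi}\,d\xi\le\frac{n\operatorname{vol}(T\times\Omega)}{(4\pi l^2)^2}\le Cl^{-2}.$$
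So the $1/l$-neighbourhood of $Z_\Omega=\{\nu_\Omega\le N/l\}$ has measure at most $C_Nl^{-2}$. Hence $Z_\Omega$ is covered by $C'_N$ discs of radius $2/l$.

Fix $0<\alpha<1$. Cover $\mathbb C$, with bounded overlap, by discs $\Omega_j$ with centres $w_j$ and radii $l_j=\langle w_j\rangle^\alpha$. Choose subordinate functions with $\sum\chi_j^2=1$ and $\sum|d\chi_j|^2\le C\langle w\rangle^{-2\alpha}$. Then
$$\|\nabla_\xi s\|^2\ge\sum_j\nu_{\Omega_j}(\xi)^2\|\chi_js\|^2-C\|\langle w\rangle^{-\alpha}s\|^2 .$$
Fix $N$ large. If $\xi$ lies in only finitely many $Z_{\Omega_j}$, this inequality and (6.1) give (6.2).

So the irregular points lie in $\limsup_jZ_{\Omega_j}$. The series $\sum l_j^{-d}$ converges when $\alpha(d+2)>2$, so that set has dimension at most $2/\alpha-2$. Now let $\alpha\to1$. ∎

**Lemma 6.2.** *If $\xi$ is regular and $\phi,\phi'\in\mathcal S$, then $s=G_\xi(\phi+\nabla_\xi^*\phi')$ and $\nabla_\xi s$ lie in $\mathcal S$. In particular $P_\xi\mathcal S\subset\mathcal S$.*

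*Proof:* We use Agmon's method. For $\varepsilon\le1$, the weight $\omega=\min\{(1+\varepsilon|w|)^N,j\}$ satisfies $|d\omega|\le N\varepsilon^{1-\alpha}\langle w\rangle^{-\alpha}\omega$. Consider
$$\|\nabla_\xi(\omega s)\|^2=\operatorname{Re}\langle\nabla_\xi s,\nabla_\xi(\omega^2s)\rangle+\|s\,d\omega\|^2 .$$
By (6.2), the last term is at most half the left side when $\varepsilon$ is small. The other term on the right is at most $C(\|\langle w\rangle\omega\phi\|+\|\omega\phi'\|)\,\|\nabla_\xi(\omega s)\|$. So $\|\nabla_\xi(\omega s)\|$ is bounded independently of $j$. Let $j\to\infty$ and use (6.2) again. ∎

### 6.2 The pair at a regular point

*Proof of (b):* Write $\boldsymbol\eta=\eta_1\sigma_1+\eta_2\sigma_2$. Then
$$\Delta_{\xi+\eta}=\Delta_\xi-2i\eta\cdot\nabla_\xi+|\eta|^2,\qquad D^*_{\xi+\eta}\phi=D_\xi^*\phi-i\phi\boldsymbol\eta .$$
By Lemma 6.2 we can solve $\Delta_{\xi+\eta}s=D^*_{\xi+\eta}\phi$ order by order in $\eta$. The solution $s_N$ up to order $N\geq1$ leaves an error $O(|\eta|^{N+1})$ in $\mathcal S$. Since (6.1) is uniform,
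$$P_{\xi+\eta}\phi=\phi-D_{\xi+\eta}s_N+O(|\eta|^{N+1})\quad\text{in }L^2 .$$

Put $\delta_\mu P=i\partial_{\xi_\mu}P$ for $\mu=1,2$, and $\delta_\mu P=[x_\mu,P]$ for $\mu=3,4$. These operators are skew-symmetric on $\mathcal S$. Hitchin's equations at $\xi$ say that $P[\delta_\mu P,\delta_\nu P]P$ is ASD. For $\psi\in V_\xi^\infty$ and each $\mu$, we find $(\delta_\mu P)\psi=-D_\xi(G_\xi\psi\,\sigma_\mu)$. The equations now follow as in (3.1). ∎

*Proof of (a):* Only the dimension remains to be found. By (b), $P_\eta$ is strongly continuous at regular points. By elliptic estimates, evaluation of elements of $V_\eta$ at $x$ is given by pairing with $L^2$ spinors $e^{-i\eta\cdot(\cdot-x)}\kappa_i$ supported near $x$, with $\kappa_i$ independent of $\eta$. So $b_\eta(x)=\sum_i\|P_\eta e^{-i\eta\cdot(\cdot-x)}\kappa_i\|^2$. Hence $N_R$ is continuous at regular points.

For $m\in\{0,1,\dots,\infty\}$, the regular points with $\dim V_\xi=m$ thus form a Borel set. Suppose it has positive dimension. By Frostman's lemma it carries a probability measure $\varpi$ of finite $d$-energy for some $d\in(0,2)$, which means that $\sum_{\lambda\neq0}|\hat\varpi(\lambda)|^2|\lambda|^{d-2}<\infty$ [15]. By Cauchy–Schwarz, $\sum_{\lambda\ne0}|\hat\varpi(\lambda)||\lambda|^{-2}<\infty$.

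Integrating the Fejér means of $N_R$ and using (5.3), we get $\int N_R\,d\varpi-\hat N_R(0)\to0$. Hence $m=k$. There are only countably many $m$, so (a) follows. ∎

*Proof of (c):* Identify $D_\xi$ with $\sqrt2(\bar\partial_\xi+\bar\partial_\xi^*)$ acting on $\Lambda^{0,0}\oplus\Lambda^{0,2}$. Let $C^\bullet$ be the complex of smooth $E_\xi$-valued $(0,\bullet)$-forms $a$ with $a,\bar\partial_\xi a\in\mathcal S$. By Lemma 6.2 the Hodge decomposition holds in $C^\bullet$. So its only cohomology is $H^1=V_\xi^\infty$, on which $w$ induces $\varphi_\xi$.

Multiplication by $w-w_0$ is bijective on the subcomplex of forms vanishing near $T\times\{w_0\}$. The quotient is the Dolbeault complex of germs along that torus. The cone of $w-w_0$ on $C^\bullet$ therefore computes the cohomology of $E_\xi|_{T\times\{w_0\}}$. Its long exact sequence is (c). ∎

### 6.3 A dense singular set

For a non-constant entire function $\gamma=\gamma_1+i\gamma_2$ of $w$, the connection $d+i(\gamma_1dx_1+\gamma_2dx_2)$ is an instanton without flat factors. Twisting by $\xi$ replaces $\gamma$ by $\gamma+\xi$. On $T$-invariant functions, $\Delta=-\partial^2+|\gamma|^2$.

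Fix a non-zero test function $\chi(w)\ge0$. Put $\boldsymbol\gamma=\gamma_1\sigma_1+\gamma_2\sigma_2$ and $\phi=\chi\boldsymbol\gamma^*$, and define
$$t=G_0D^*\phi,\qquad J(\gamma)=\|\langle w\rangle^NDt\|\in[0,\infty].$$
If $J(\gamma)=\infty$, then $P_0\phi\notin\mathcal S$.

The function $J$ is lower semicontinuous for locally uniform convergence. Indeed, along a convergent sequence the solutions $t$ have bounded energy, so they have a weak limit which is a solution of finite energy. Truncation and logarithmic cut-offs show that this limit lies in $\dot H^1_0$, so it is the solution $t$ for the limiting $\gamma$.

**Lemma 6.3.** *There is an absolute constant $N$ such that $J(pe^{-\varepsilon w})=\infty$ for every polynomial $p\ne0$ and every $\varepsilon>0$.*

*Proof:* We have $t=-isI+t'$, where $s=G_0(\chi|\gamma|^2)>0$ and $t'$ takes values in the real quaternions. The coefficient of $i$ in $Dt$ is $t'\boldsymbol\gamma^*-\partial_\mu s\,\sigma_\mu^*$.

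On the sector $|\arg w|<\pi/4$, $\gamma$ decays exponentially. If $J<\infty$, then (6.1) shows that $\langle w\rangle^Nds\in L^2$ there. Let $a_j$ be the mean of $s$ over the part $2^j<|w|<2^{j+1}$ of the sector. Poincaré's inequality gives $a_{j+1}-a_j=O(2^{-Nj})$.

Also $a_j\to0$, because $ds$ and $\gamma s$ lie in $L^2(\mathbb C)$ and $\gamma$ is large in the opposite sector. So $a_j=O(2^{-Nj})$. But Harnack's inequality gives $a_{j+1}\ge ca_j$ for large $j$, with $c>0$ absolute. Take $N$ with $2^{-N}<c$. ∎

These functions are dense, so $\{J=\infty\}$ is a dense $G_\delta$. By Baire's theorem, some $\gamma$ has $J(\gamma+\xi)=\infty$ for all rational $\xi$. By semicontinuity this holds on a dense $G_\delta$ of $\xi$, which completes the proof of Main Theorem 2.

For this instanton no $\Delta_\xi$ is invertible on $L^2$, since invertibility is an open condition that implies regularity.

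## 7 Further remarks

### 7.1 Finite energy

Take a smooth solution of Hitchin's equations, of finite rank, on the complement of a finite set $\Sigma\subset\hat T$. Let $Q$ consist of all $u\in L^2$ with $\nabla^Bu,\Phi u,\Phi^*u\in L^2$. Truncation and logarithmic cut-offs show that test sections are dense in $Q$. So we have a complete Higgs pair.

By Kato's inequality $|u|\in H^1(\hat T)\subset L^4$. Together with Rellich's lemma away from $\Sigma$, this makes the inclusion $Q\subset H$ compact. The pair is therefore admissible exactly when the $X_\mu$ have no joint eigenvector.

For an instanton of finite energy, Mochizuki [16] shows the following. The curvature tends to zero. The restrictions of $E$ to $T\times\{w\}$ are semistable of degree zero for large $w$, and their spectra converge as $w\to\infty$. Off the resulting finite set $\Sigma$, the spaces $V_\xi$ form a wild harmonic bundle.

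Consequently (6.2) holds with $\alpha=0$, locally uniformly off $\Sigma$. So the test sections of that bundle lie in $Q_0$, and our transform is the pair just described. Thus Main Theorem 1 for finite $k$ agrees with [12, 16].

### 7.2 't Hooft flux

Let $\lambda_1,\lambda_2$ be a basis of $\Lambda$, and let $\zeta$ be a root of unity of order $d$. A *twisted instanton* is an ASD unitary connection on $\mathbb R^4$, with lifts $U_1,U_2$ of these two translations which preserve it and satisfy $U_1U_2=\zeta U_2U_1$. Every $PU(n)$ instanton on $M$ comes from a twisted $SU(n)$ instanton, and $\zeta$ is its flux. The charge $k$ is computed over one period cell of $\Lambda$.

A *twisted Higgs pair* is a Higgs pair for the lattice $d\Lambda$, together with unitaries $U_1,U_2$ of $H$. These satisfy (1.1) for $\lambda_1,\lambda_2$, as well as $U_1U_2=\zeta U_2U_1$ and $U_j^d=U_{d\lambda_j}$. A transform of this kind on four-tori was given by González-Arroyo [8].

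**Theorem 7.1.** *The Nahm transform is a bijection, on isomorphism classes, from twisted instantons of rank $n$ without parallel sections to admissible twisted Higgs pairs of index $n$. The rank of the pair is $d^2k$, and $k\in\frac1d\mathbb N\cup\{\infty\}$.*

*Proof:* Apply Main Theorem 1 to $d\Lambda$. Both transforms carry the $U_j$ along, and the uniqueness in Proposition 5.1 shows that isomorphisms respect them. Finally, $U_1$ and $U_2$ act on the fibres $V_\xi$, so a finite rank is divisible by $d$. ∎

Instantons of charge $1/n$, called centre vortices, were found numerically for $n=2$ by González-Arroyo and Montero [9]. Ford and Pawlowski [6, 7] studied that case through the Nahm transform. Hayashi and Tanizaki [10] treat general $n$ under their scaling ansatz.

**Theorem 7.2.** *Let $\zeta$ have order $n\ge2$. Up to translation and gauge equivalence, there is exactly one $PU(n)$ instanton on $T\times\mathbb C$ with flux $\zeta$ and charge $1/n$.*

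*Proof:* The parallel sections of the lift form a module over $U_1,U_2$, so their space has dimension $0$ or $n$. As the connection is not flat, there are none. The transform is a smooth pair of rank $n$ off a finite subset of $\hat T_n$, the torus dual to $n\Lambda$.

The $U_j$ generate $\operatorname{End}V_\xi$ and commute with $\varphi$. So $\varphi$ is a scalar holomorphic function and $B$ is flat. By Main Theorem 2(c), $\varphi(\xi)=w$ implies that $E_\xi$ has $n$ independent holomorphic sections on the torus over $w$. For large $w$, semistability allows at most one such $\xi$. So $\varphi$ is meromorphic by Picard's theorem, and then constant, since non-constant elliptic functions have degree at least two.

The bundle $\operatorname{End}V$ is the restriction of a fixed flat algebra bundle $\mathcal A$ on $\hat T_n$, defined by
$$U_1U_2=\zeta U_2U_1,\qquad U_j^n=e^{-in\xi\cdot\lambda_j},\qquad\nabla U_j=-i(\lambda_j\cdot d\xi)\,U_j .$$
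Conversely, take any flat unitary $V$ off a finite set with $\operatorname{End}V=\mathcal A$, and any constant $\varphi$. The only parallel sections of $\mathcal A$ are the scalars. So $V$ is irreducible and the pair is admissible. The local monodromies of $V$ are scalar.

At $(z,w)=(0,\varphi)$, the cokernel of $\mathcal D$ is the space of $L^2$ harmonic one-forms with values in $V$. By Zucker's theorem [19] this is $H^1(\hat T_n,j_*V)$, where $j$ is the inclusion of the punctured torus. Its Euler characteristic shows that the index is $n$ times the number of non-trivial local monodromies. So the index is $n$ exactly when there is one puncture.

Such a $V$ exists, because the fundamental group of a once-punctured torus is free. The trace of the curvature of its inverse transform is an $L^2$ harmonic form on $M$, hence zero. So the associated $PU(n)$ instanton has charge $1/n$.

Multiplying the $U_j$ by phases moves the puncture to the origin without changing the $PU(n)$ instanton. Then $V$ is unique up to a flat line bundle, which extends over the puncture. Changing this line bundle and the constant $\varphi$ adds constants to the $X_\mu$, and this translates the instanton. ∎
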